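# Rigidity of Anosov Diffeomorphisms with at Most Exponential Shadowing

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that an Anosov diffeomorphism with global product structure is topologically conjugate to an affine map of an infranilmanifold, as soon as its shadowing error along unstable leaves grows at most exponentially. No pinching, invariant volume or transitivity is assumed. As an application, we classify in every codimension the Anosov flows with transversely affine weak stable foliation.*

## 1. Introduction

Call an Anosov diffeomorphism *algebraic* if it is topologically conjugate to a hyperbolic affine map of an infranilmanifold. Conjecturally, every Anosov diffeomorphism is algebraic. This is known in codimension one (**[Fr]**, **[Ne]**), on infranilmanifolds (**[Fr]**, **[Ma]**), and for pinched spectrum (**[BM]**, see also **[Nk]**). It is also known in the presence of various invariant structures (**[BL]**, **[KS]**, **[Fa]**, **[Z]**). In particular, Y. Fang settled in **[Fa]** the volume-preserving uniformly quasiconformal case, with both dimensions at least two. Here we replace such structures by a coarse bound on the holonomy of one foliation.

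Let $f$ be a $C^1$ Anosov diffeomorphism of a closed connected Riemannian manifold $M$. Let $\widetilde M$ be the universal cover, $d$ its distance, $\Gamma$ the deck group and $F$ a lift of $f$. Write $W^+_x$, $W^-_x$ for the unstable and stable leaves in $\widetilde M$, and $d^\pm$ for their intrinsic distances. We say that $f$ has *global product structure* if $W^+_x\cap W^-_y$ is a single point $[x,y]$ for all $x,y\in\widetilde M$.

A *$D$-pseudo-orbit* is a sequence $x_0,\dots,x_m$ in $\widetilde M$ with $d(Fx_i,x_{i+1})\le D$. The point $[x_0,F^{-m}x_m]$ has the past of $x_0$ and, after time $m$, the future of $x_m$. We measure the shadowing error by
$$\Delta_D(n)=\sup\ d^+\big(x_0,[x_0,F^{-m}x_m]\big),$$
where the supremum is over all $D$-pseudo-orbits with $m\le n$. It does not depend on the lift $F$.

**Theorem 1.** *For a $C^1$ Anosov diffeomorphism $f$, the following are equivalent.*

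*(i) $f$ is algebraic.*

*(ii) $f$ has global product structure and $\Delta_D$ is bounded for every $D$.*

*(iii) $f$ has global product structure and $\liminf_{n\to\infty}\frac1n\log\Delta_D(n)<\infty$ for every $D$.*

The closest earlier result is due to A. Hammerlindl. He proved in **[H]** that $f$ is algebraic if and only if it has global product structure and $d^+(x,[x,y])+d^-(y,[x,y])$ is bounded by a polynomial in $d(x,y)$. Like **[BM]**, he deduces polynomial growth of $\Gamma$ and applies Gromov's theorem. Condition (iii) puts no bound on stable distances and gives no evident growth estimate for $\Gamma$. We shall instead construct the nilpotent quotients of $\Gamma$ one layer at a time.

To state the result behind this construction, assume global product structure. Replace $f$ by a power, so that $F$ has a fixed point $o$, multiplies $d^+$ by at least $2$ and multiplies $d^-$ by at most $1/2$. Condition (iii) is preserved. Put $S=W^-_o$ and $U=W^+_o$. The map $(s,u)\mapsto[s,u]$ identifies $\widetilde M$ with $S\times U$, and $\Gamma$ and $F$ act by product homeomorphisms. Write $F_*\gamma=F\gamma F^{-1}$.

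A *block* is a pair $(Z,\Gamma')$ such that:

- $Z=S'\times U'$, where $S'\subset S$ and $U'\subset U$ are closed connected sets containing $o$, and $F(Z)=Z$;
- $\Gamma'$ is a subgroup of $\Gamma$ with $F_*\Gamma'=\Gamma'$, which preserves $Z$ and acts cocompactly on it.

The block is *nontrivial* if $U'\ne\{o\}$. A pseudo-metric $\rho$ on $U'$ is *admissible of rate $a>1$* if it is continuous, $\Gamma'$-invariant and, for some $b$, satisfies
$$a\,\rho(u,v)\le\rho(Fu,Fv)\le b\,\rho(u,v).$$

**Theorem 2.** *Let $f$ have global product structure. Suppose that, for some $a>1$, every nontrivial block carries a nonzero admissible pseudo-metric of rate $a$. Then $f$ is algebraic.*

Theorem 1 shows in particular that half of the bound in **[H]** suffices.

**Corollary 1.** *If $f$ has global product structure and $d^+(x,[x,y])$ is bounded by a polynomial in $d(x,y)$, then $f$ is algebraic.*

The next two statements do not assume global product structure. A *rectangle* is a continuous map $[0,1]^2\to M$ sending horizontal segments into unstable leaves and vertical segments into stable leaves. The diameters of its sides are measured in the leaves.

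**Corollary 2.** *Suppose that, for some $C$, every rectangle whose left side has diameter at most $1$ satisfies $\operatorname{diam}(\text{top})\le C(1+\operatorname{diam}(\text{bottom}))$. Then $f$ is algebraic.*

**Corollary 3.** *Let $\phi_t$ be a $C^\infty$ Anosov flow on a closed connected manifold. If its weak stable foliation has a transverse affine structure, with charts that need only be continuous, then $\phi_t$ is topologically orbit equivalent to the suspension of a hyperbolic affine map of an infranilmanifold.*

The codimension one case of Corollary 3 goes back to J. Plante **[Pl]**.

These results do not settle the general conjecture. We do not prove that global product structure always holds, or that it suffices without a growth condition.

Section 2 contains the lemmas on blocks. Theorem 2 is proved in Section 3. In Section 4 we construct admissible pseudo-metrics from (iii), and obtain Theorem 1 and its corollaries.

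## 2. Preliminaries

### 2.1. Blocks and chains

We keep the normalization of the introduction. Choose $L\ge2$ such that $F^{\pm1}$ are $L$-Lipschitz. For $s\in S$, put $d_s(u,v)=d^+((s,u),(s,v))$. This function of $(s,u,v)$ is continuous and $\Gamma$-invariant, and
$$2\,d_s(u,v)\le d_{Fs}(Fu,Fv)\le L\,d_s(u,v).$$
Continuity of the bracket and compactness of $M$ give
$$\sup_{d(x,y)\le R}\big(d^+(x,[x,y])+d^-(y,[x,y])\big)<\infty\quad\text{for every }R.\tag{1}$$
Every statement of this section about $U'$ has a counterpart about $S'$, obtained by inverting $F$.

**Lemma 2.1.1.** *Let $(Z,\Gamma')$ be a block.*

*(a) $\Gamma'$ is finitely generated, and all its orbits in $U'$ are dense.*

*(b) There is $N$ such that, for $s\in S'$ and $u,v\in U'$ with $d_s(u,v)\le2$, there is a chain $u=u_0,\dots,u_N=v$ in $U'$ with $d_s(u_i,u_{i+1})<1/L$.*

*(c) $U'$ is path connected and locally path connected.*

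*Proof.* (a) The group acts properly and cocompactly on the connected space $Z$, so it is finitely generated. Choose a compact set $S_0\times U_0\subset Z$ whose translates cover $Z$. Given $u,v\in U'$ and $n$, choose $\gamma_1,\gamma_2\in\Gamma'$ with $\gamma_1F^nu\in U_0$ and $\gamma_2(o,F^nv)\in S_0\times U_0$. Then $d_o(F^nv,\gamma_2^{-1}\gamma_1F^nu)\le C$, with $C$ independent of $n$. Applying $F^{-n}$ gives a point of $\Gamma'u$ within $2^{-n}C$ of $v$.

(b) Each triple $(s,u,v)$ has such a chain, of some length, because $U'$ is connected. The same interior vertices work for nearby triples. The set of triples is compact modulo $\Gamma'$.

(c) Apply $F$ to each step of the chain, subdivide it by (b), and pull back. After $k$ rounds we have $N^k$ steps of length less than $2^{1-k}$. All later vertices inserted in such a step stay within $2^{1-k}N$ of its origin. The chains therefore converge to a path in $U'$ from $u$ to $v$, staying within $2N$ of $u$. Conjugating by powers of $F$, we see that close points are joined by small paths. $\square$

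### 2.2. Two consequences of global product structure

In both lemmas we take extremal orbit segments and insert a deck transformation by means of the bracket. The first proof adapts the familiar argument that an irreducible set of matrices with joint spectral radius one generates a bounded semigroup.

Fix a block $(Z,\Gamma')$ and a compact set $K_0\subset Z$ with $\Gamma'K_0=Z$. Let $\psi\ge0$ be a compactly supported Lipschitz function on $\widetilde M$ that is positive on $K_0$.

**Lemma 2.2.1.** *In every finite-dimensional complex representation of $\Gamma'\rtimes_{F_*}\mathbb Z$, a finite index subgroup of $\Gamma'$ acts unipotently.*

*Proof.* It suffices to show that each composition factor $\varrho$ of the restriction to $\Gamma'$ has finite image. The isomorphism classes of these factors are permuted by $F_*$. After replacing $F$ by a power, there is thus a matrix $T$ with $\varrho(F_*\gamma)=T\varrho(\gamma)T^{-1}$.

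Suppose that some $\varrho(\gamma)$ has an eigenvalue $t$ which is not a root of unity. A finitely generated field contains $t$ and the entries of $T$ and of $\varrho(\Gamma')$. By Lemma 4.1 of **[T]**, this field embeds in a local field $\mathbb K$ in which $|t|\ne1$. The representation remains irreducible over $\mathbb K$, and its image is unbounded.

For $z\in Z$, define the norm $|w|_z=\sum_{\gamma\in\Gamma'}\psi(\gamma z)|\varrho(\gamma)w|$. Then $|\varrho(\gamma)w|_{\gamma z}=|w|_z$, and the norms at points within distance $1$ are uniformly comparable. Let $m_n$ be the maximum over $z\in Z$ of the norm of $T^n$ from $|\cdot|_z$ to $|\cdot|_{F^nz}$. We have $m_{2n}\le m_n^2$.

Translating a maximizing point in two ways, we find $x_n,y_n\in K_0$, vectors $v_n$ and linear forms $\ell_n$ such that
$$|v_n|\asymp1,\qquad|\ell_n|\asymp1,\qquad|T^{-n}v_n|_{F^{-n}x_n}\le C/m_n,$$
$$|T^nw|_{F^ny_n}\ge C^{-1}m_n|\ell_n(w)|\quad\text{for all }w.$$

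Fix $\gamma\in\Gamma'$ and put $z=[\gamma x_n,y_n]\in Z$. By (1), for $n$ large, $F^{-n}z$ is within distance $1$ of $F^{-n}\gamma x_n$, and $F^nz$ is within distance $1$ of $F^ny_n$. The vector $T^{-n}\varrho(\gamma)v_n$ therefore has norm at most $C'/m_n$ at $F^{-n}z$. Applying $T^{2n}$ gives
$$m_n|\ell_n(\varrho(\gamma)v_n)|\le C''m_{2n}/m_n\le C''m_n,$$
where $C''$ does not depend on $\gamma$.

Along a subsequence, $v_n\to v\ne0$ and $\ell_n\to\ell\ne0$. The coefficient $\ell(\varrho(\gamma)v)$ is bounded on $\Gamma'$. By irreducibility, the translates of $v$ and of $\ell$ span the space and its dual. So $\varrho(\Gamma')$ is bounded, a contradiction.

All eigenvalues are therefore roots of unity. They have bounded degree over a finitely generated field, so only finitely many traces occur. An irreducible linear group with finitely many traces is finite, by Burnside's theorem. $\square$

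**Lemma 2.2.2.** *$F_*$ has no eigenvalue of modulus one on $H_1(\Gamma';\mathbb R)$.*

*Proof.* Otherwise there is a nonzero homomorphism $\chi:\Gamma'\to\mathbb C$ with $\chi\circ F_*=\zeta\chi$ and $|\zeta|=1$. Using $\psi$, construct a locally Lipschitz function $\beta:Z\to\mathbb C$ with $\beta(\gamma z)=\beta(z)+\chi(\gamma)$. The function
$$c_n(z)=\zeta^{-n}\beta(F^nz)-\zeta^n\beta(F^{-n}z)$$
is $\Gamma'$-invariant. It is $O(n)$, since $\beta\circ F-\zeta\beta$ is bounded.

Let $x_n\in K_0$ maximize $|c_n|$, and fix $\gamma$ with $\chi(\gamma)\ne0$. By (1),
$$c_n([x_n,\gamma^{\pm1}x_n])=c_n(x_n)\pm\chi(\gamma)+O(2^{-n}).$$
For one of the two signs, the squared modulus is at least $|c_n(x_n)|^2+|\chi(\gamma)|^2-O(n2^{-n})$. This contradicts maximality for large $n$. $\square$

### 2.3. A packing lemma

We shall use the theorem of Montgomery and Zippin in the following form (see **[MZ]** and **[Gr]**). If a locally compact, connected, locally connected, finite-dimensional metric space has a transitive isometry group, then this group is a Lie group.

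**Lemma 2.3.1.** *Let $\rho$ be an admissible pseudo-metric on a block, and let $\pi:U'\to Q$ be the quotient metric space.*

*(a) Closed balls in $Q$ are compact.*

*(b) For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $(s,u)\in Z$ and $\rho(\pi u,q)\le\eta$, then $q=\pi v$ for some $v\in U'$ with $d_s(u,v)\le\varepsilon$.*

*(c) The closure $H$ of the image of $\Gamma'$ in $\operatorname{Isom}(Q)$ is a Lie group with finitely many components. It acts transitively, with compact stabilizers, and is normalized by $F$.*

*Proof.* Let $B$ be the closed unit $d_o$-ball about $o$ in $U'$. Let $P_n(\varepsilon)$ be the largest size of an $\varepsilon$-separated subset of $\pi(F^nB)$. By cocompactness, $\rho$ is uniformly continuous with respect to $d_o$. Since $F^n$ is $L^n$-Lipschitz and $\rho$ has rate $a$,
$$P_n(\varepsilon)\le C_\varepsilon L^{n\dim U},\qquad P_{n+k}(a^k\varepsilon)\ge P_n(\varepsilon).\tag{2}$$

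Suppose that some ball of radius $r$ in $Q$ contains an infinite $\varepsilon$-separated set. Orbits are dense, so every open ball of radius $r+1$ does too. Fix an integer $m$. By cocompactness there is $R$ such that every $u\in U'$ has, within $d_o$-distance $R$, a set of $m$ points which are $\varepsilon$-separated for $\rho$ and within $\rho$-distance $r+1$ of $u$.

For $n$ large, the $R$-neighborhood of $F^nB$ in $U'$ lies in $F^{n+1}B$. Choose $k$, independent of $m$, with $a^k\varepsilon\ge2r+2+\varepsilon$. Then, for all large $n$,
$$P_{n+1}(\varepsilon)\ge m\,P_n(2r+2+\varepsilon)\ge m\,P_{n-k}(\varepsilon).$$
For $m>L^{(k+1)\dim U}$ this contradicts (2). Hence closed balls in the completion $\overline Q$ are compact.

By cocompactness again, there is $R$ such that, for every $(s,u)\in Z$, the image of the $d_s$-ball of radius $R$ about $u$ comes within $1/b$ of every point $q\in\overline Q$ with $\rho(\pi u,q)\le1$. Given such a $q$, use this fact repeatedly, applying $F$ after each step. We obtain $v_0=u,v_1,\dots$ with
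$$d_s(v_j,v_{j+1})\le2^{-j}R,\qquad\rho(F^j\pi v_j,F^jq)\le1.$$
The limit $v$ satisfies $\pi v=q$ and $d_s(u,v)\le2R$. Thus $Q=\overline Q$, which proves (a). Conjugating by powers of $F$ proves (b).

In particular $\pi$ is open, so $Q$ is connected and locally connected. By (2), $P_0(a^{-n})\le C_1L^{n\dim U}$. Therefore $\pi(B)$ has finite dimension, and so does $Q=\bigcup_nF^n\pi(B)$. The orbits of $H$ are closed by (a) and dense by Lemma 2.1.1, so $H$ is transitive. It is a Lie group by the theorem quoted above. Its stabilizers are compact and $Q$ is connected, so it has finitely many components. Finally, the homeomorphism $F$ of $Q$ normalizes the image of $\Gamma'$, hence also its closure. $\square$

## 3. The proof of Theorem 2

### 3.1. An expanding eigenvalue

**Lemma 3.1.1.** *Suppose that a block $(Z,\Gamma')$ carries a nonzero admissible pseudo-metric of rate $a$. Then $\Gamma'$ has a characteristic finite index subgroup $\Gamma^0$ such that $F_*$ has an eigenvalue of modulus at least $a$ on $H_1(\Gamma^0;\mathbb R)$.*

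*Proof.* Let $Q$ and $H$ be as in Lemma 2.3.1, and let $\alpha$ be conjugation by $F$ on $H$. The adjoint action and $D\alpha$ define a representation of $\Gamma'\rtimes\mathbb Z$ on the Lie algebra $\mathfrak h$. By Lemma 2.2.1, a finite index subgroup $\Gamma^0$ acts unipotently. We may take it characteristic, with image in the identity component $H^0$. This image is dense in $H^0$. Thus $\operatorname{Ad}(H^0)$ is unipotent and $H^0$ is nilpotent.

The group $H^0$ acts faithfully and transitively on $Q$. Its compact subgroups are central, so its stabilizers are trivial. Put $q=\pi o$. The maximal compact subgroup of $H^0$ is $\alpha$-invariant, so its orbit through $q$ is bounded and $F$-invariant. This orbit must be a point. Hence $H^0$ is simply connected, and $H^0/[H^0,H^0]\cong\mathbb R^k$ with $k\ge1$.

For $0\ne X\in\mathfrak h$, the triangle inequality along a one-parameter subgroup gives
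$$0<a^n\rho(q,\exp(X)q)\le\rho\big(q,\exp(D\alpha^nX)q\big)\le C(1+|D\alpha^nX|).$$
So all eigenvalues of $D\alpha$ have modulus at least $a$. The image of $\Gamma^0$ in $\mathbb R^k$ is dense. We obtain an equivariant surjection $H_1(\Gamma^0;\mathbb R)\to\mathbb R^k$, and the lemma follows. $\square$

### 3.2. A smaller block

**Lemma 3.2.1.** *Let $(Z,\Gamma')$ be a block, and let $\Gamma''$ be the kernel of $\chi:\Gamma'\to V=H_1(\Gamma';\mathbb R)$. Then there is a block $(Z'',\Gamma'')$ with $Z''\subset Z$.*

*Proof.* By Lemma 2.2.2, the map $A$ induced by $F_*$ on $V$ is hyperbolic. Write $V=V^-\oplus V^+$, with norms adapted to $A$. Choose a continuous $\chi$-equivariant map $\beta=(\beta^-,\beta^+):Z\to V$. Since $\beta F-A\beta$ is bounded, the limits
$$h^\pm=\lim_{n\to\infty}A^{\mp n}\beta^\pm F^{\pm n}$$
exist uniformly, as in **[Fr]**. The map $h=(h^-,h^+)$ is equivariant and satisfies $hF=Ah$. It has the form $h(s,u)=(p^-(s),p^+(u))$, and $h(o)=0$.

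Put $Z''=h^{-1}(0)$. This is a closed $F$-invariant product set. The quotient $Z''/\Gamma''$ is a fiber of the induced map $Z/\Gamma'\to V/\chi(\Gamma')$, so it is compact. It remains to prove that the fibers of $p^\pm$ are connected. We treat $p=p^+$.

Define
$$\rho_1(u,v)=|p(u)-p(v)|,\qquad\rho_2(u,v)=\inf_c\ \operatorname{diam}p(c),$$
where $c$ ranges over the paths from $u$ to $v$ in $U'$. Both pseudo-metrics are admissible, by Lemma 2.1.1(c). The projection of $\chi(\Gamma')$ to $V^+$ spans $V^+$ and is invariant under the contraction $A^{-1}$, so it is dense. By Lemma 2.3.1(a), applied to $\rho_1$, the image of $p$ is closed. Thus $p$ is onto.

We claim that $p(u)=p(v)$ implies $\rho_2(u,v)=0$. Let $Q$ and $H$ be associated with $\rho_2$. The map $Q\to V^+$ induced by $p$ is equivariant for a continuous surjective homomorphism $H\to V^+$. It is therefore a fiber bundle of homogeneous spaces. The base is contractible and $Q$ is connected, so the fibers are path connected.

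Hence, for every $\eta>0$, we can join $u$ to $v$ by a chain in their $p$-fiber with $\rho_2$-steps less than $\eta$. Fill each step with a path whose $p$-image has diameter less than $\eta$. This gives $\rho_2(u,v)\le2\eta$ and proves the claim.

Now take $\varepsilon=1/(3L)$, and let $\eta$ be given by Lemma 2.3.1(b) for $\rho_1$. Consider the triples $(s,u,v)$ with $d_s(u,v)\le1$ and $p(u)=p(v)$. By the claim, each has a chain from $u$ to $v$ whose $d_s$-steps are less than $\varepsilon$ and on which $|p-p(u)|<\eta$. By cocompactness, the number of steps can be bounded uniformly.

Move every interior vertex by at most $\varepsilon$ into the fiber of $u$. The new steps are less than $1/L$. The subdivision of Lemma 2.1.1(c) can therefore be carried out inside the fibers of $p$, and it joins $u$ to $v$ by a path in their fiber. Conjugating by a power of $F$ removes the restriction $d_s(u,v)\le1$. $\square$

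### 3.3. Nilmanifold factors

Start with the block $(Z_0,\Gamma_0)=(\widetilde M,\Gamma)$. If $(Z_j,\Gamma_j)$ is nontrivial, Lemma 3.1.1 gives a subgroup $\Gamma_j^0$. Apply Lemma 3.2.1 to the block $(Z_j,\Gamma_j^0)$ to obtain $(Z_{j+1},\Gamma_{j+1})$.

All these subgroups are characteristic in $\Gamma$. The quotient $\Gamma_j^0/\Gamma_{j+1}$ is a lattice in $V_j=H_1(\Gamma^0_j;\mathbb R)$. On $V_j$, the map $F_*$ is hyperbolic and has an eigenvalue of modulus at least $a$.

**Lemma 3.3.1.** *If $(Z_j,\Gamma_j)$ is defined, then $\Gamma/\Gamma_j$ is virtually nilpotent and $j\log a\le h_{top}(f)$.*

*Proof.* The group $\Gamma\rtimes\mathbb Z$ acts on each $V_i$ by conjugation. Apply Lemma 2.2.1 to $(\widetilde M,\Gamma)$. A finite index subgroup of $\Gamma$ then acts unipotently on $V_i$, and trivially on the finite group $\Gamma_i/\Gamma_i^0$, for all $i<j$. Its image in $\Gamma/\Gamma_j$ is nilpotent.

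Choose a characteristic torsion-free nilpotent subgroup $\Lambda$ of finite index in $\Gamma/\Gamma_j$. Let $G$ be its Mal'cev completion, and $A$ the automorphism of $G$ induced by $F_*$. The Lie algebra of $G$ has an invariant filtration with quotients $V_0,\dots,V_{j-1}$. So $A$ is hyperbolic. Its entropy on $\Lambda\backslash G$ is the sum of $\log|\lambda|$ over its expanding eigenvalues, hence is at least $j\log a$.

By Franks's semiconjugacy theorem for hyperbolic nilmanifold automorphisms **[Fr]**, there is a continuous map $h:\widetilde M\to G$ with $hF=Ah$, equivariant for the preimage of $\Lambda$ in $\Gamma$. It sends stable and unstable leaves into stable and unstable leaves. It is thus a product map for the global product structures of $F$ and $A$.

The image of $h$ is closed, by cocompactness. It is therefore a product of two closed $\Lambda$-invariant sets. By Lemma 2.1.1(a), applied to the algebraic model, $h$ is onto. So the nilmanifold automorphism is a factor of a finite cover of $f$, which gives the inequality. $\square$

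The construction must therefore reach a trivial block $(Z_j,\Gamma_j)$. The group $\Gamma_j$ then preserves the leaf $W^-_o$. Stable leaves in $M$ are simply connected, so $\Gamma_j=1$.

For this $j$, the group $\Lambda$ has finite index in $\Gamma$, and the fibers of $h$ have uniformly bounded diameter. Two points of one unstable leaf with the same image stay at bounded distance under $F^n$. By (1) they stay at bounded leaf distance, so they coincide. The same holds on stable leaves. Being a proper surjective product map, $h$ is a homeomorphism.

Finally, let $g$ be a deck transformation or a lift of the original diffeomorphism. We check that $hgh^{-1}$ is affine. Conjugation by $g$ on $\Lambda$ extends to an automorphism $\alpha$ of $G$. Since $\Gamma/\Lambda$ is finite, $gF^mg^{-1}=\lambda_0F^m$ for some $m\ge1$ and $\lambda_0\in\Lambda$.

Put $c=h(go)$ and $\bar g(x)=\alpha(x)c$. Both $\bar g$ and $hgh^{-1}$ are $\alpha$-equivariant and conjugate $A^m$ to $\lambda_0A^m$. So $\kappa=\bar g^{-1}hgh^{-1}$ commutes with $\Lambda$ and with $A^m$. The set $\{x^{-1}\kappa(x):x\in G\}$ is then bounded and $A^m$-invariant. By hyperbolicity it is trivial, and $hgh^{-1}=\bar g$.

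Thus $h$ identifies $M$ with an infranilmanifold, and the original diffeomorphism with a hyperbolic affine map. Theorem 2 is proved. $\square$

## 4. Proof of Theorem 1

### 4.1. A chain pseudo-metric

Fix a nontrivial block and put $\theta=2/3$. For $k\ge0$, a *step of level $k$* is a triple $(s,u,v)\in S'\times U'\times U'$ with
$$d_{F^ks}(F^ku,F^kv)<1.$$
We call $s$ its *frame*. Define
$$\rho(u,v)=\inf\sum_i\theta^{k_i},$$
where the infimum is over the finite chains of steps from $u$ to $v$, with levels $k_i\ge0$ and arbitrary frames.

This pseudo-metric is finite, continuous and $\Gamma'$-invariant. The map $F^{-1}$ raises levels by one. The map $F$ lowers positive levels by one, and sends a step of level $0$ to a pair joined by $N$ steps of level $0$. Hence $\rho$ is admissible of rate $3/2$.

**Lemma 4.1.1.** *If (iii) holds, then $\rho$ is not identically zero.*

*Proof.* We compare chains with arbitrary frames to chains with a single frame.

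*Step 1: the growth rate in a single frame.* For $m\ge1$, let $E_m(R)\le\infty$ be the least number with the following property. Whenever $d_s(u,v)\le1$, there is a chain from $u$ to $v$ of at most $E_m(R)$ steps of level $m$, all with frame $s$, whose vertices lie within $d_s$-distance $R$ of $u$.

By the proof of Lemma 2.1.1, $E_m(2N)\le N^m$. Refining every step of a chain gives
$$E_{m+m'}(R+2^{-m}R')\le E_m(R)\,E_{m'}(R').$$
Put $R_0=4N$ and $E_m=E_m(R_0)$. Then $E_{m+2}\le N^2E_m(2R_0)$, and consequently
$$E_{m+m'+2}\le N^2E_m\,E_{m'}(R')\qquad\text{whenever }R'\le2^mR_0.\tag{3}$$
In particular, the sequence $N^2E_{m-2}$ is submultiplicative, so $\mu=\lim E_m^{1/m}$ exists. A chain of level $m$ with frame $s$ needs at least $2^md_s(u,v)$ steps. Since the block is nontrivial, $\mu\ge2$.

*Step 2: short chains with varying frames.* Suppose that $\rho\equiv0$. Every triple with $d_s(u,v)\le1$ then has a chain $(s_i,u_i,u_{i+1})$ of total weight less than $1$. The same frames and interior vertices work for nearby triples. By cocompactness, there are $K$ and $D_0$ such that we may always arrange
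$$1\le k_i\le K,\qquad\sum_i\theta^{k_i}\le1,\qquad d\big((s,u),(s_i,u_i)\big)\le D_0.$$
Conjugating by $F^k$, we can replace any step of level $k$ by steps with levels in $[k+1,k+K]$, without increasing the weight.

Fix $n$ and a triple with $d_s(u,v)\le1$. Repeat this replacement on steps of level less than $n$, until all levels lie in $[n,n+K)$. The resulting chain has at most $\theta^{-n-K}$ steps.

Consider one of its steps $(s',u',v')$. Let $z_0=(s,u),z_1,\dots,z_r=(s',u')$ record the frames and initial vertices of its successive ancestors. Their levels satisfy $0=l_0<\dots<l_{r-1}<n\le l_r$, and
$$d(F^{l_j}z_j,F^{l_j}z_{j+1})\le D_0.$$
Put $x_0=z_0$, and $x_i=F^iz_{j+1}$ for $l_j<i\le l_{j+1}$. Then $x_0,\dots,x_n$ is an $LD_0$-pseudo-orbit ending at $F^n(s',u')$.

*Step 3: return to the original frame.* Let $m>n$. Replace each step $(s',u',v')$ by at most $E_{m-n}$ steps of level $m$ with frame $s'$, so that every new vertex $w$ satisfies $d_{F^ns'}(F^nu',F^nw)\le R_0$. In the pseudo-orbit above, replace the last point by $F^n(s',w)$. With $D=LD_0+R_0$, we obtain
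$$d_s(u,w)\le\Delta_D(n).$$

The points $(s,w)$ and $(s',w)$ lie on one stable leaf. Their distance is bounded in terms of $n$ alone, and by (1) so is their stable distance. Their images under $F^m$ are therefore uniformly close when $m$ is large.

By uniform continuity, there is $m(n)$ such that, for $m\ge m(n)$, consecutive vertices $w,w'$ satisfy $d_{F^ms}(F^mw,F^mw')\le2$. Subdivide once more by Lemma 2.1.1(b). After increasing $m(n)$ if necessary, we get
$$E_{m+1}\big(\Delta_D(n)+1\big)\le N\theta^{-n-K}E_{m-n}\qquad(m\ge m(n)).\tag{4}$$

*Step 4: comparison.* By (iii), there is a positive integer $c$ such that $\Delta_D(n)+1\le2^{cn}$ for infinitely many $n$. For each such $n$, (3) and (4) give
$$E_{cn+m+3}\le N^3\theta^{-n-K}E_{cn}\,E_{m-n}\qquad\text{for all large }m.$$
Iterating this inequality in $m$, with $n$ fixed, yields
$$\mu^{(c+1)n+3}\le N^3\theta^{-n-K}E_{cn}.$$
Take $n$-th roots and let $n\to\infty$. We obtain $\mu^{c+1}\le\theta^{-1}\mu^c$, that is, $\mu\le3/2$. This contradicts $\mu\ge2$. $\square$

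Lemma 4.1.1 and Theorem 2 show that (iii) implies (i). Clearly (ii) implies (iii).

It remains to deduce (ii) from (i). A lifted topological conjugacy and its inverse are uniformly continuous, both in the cover and along the leaves. We may therefore assume that $F$ is an affine map of a simply connected nilpotent group $G$, with hyperbolic linear part $A$. Its leaves are the cosets $xG^\pm$ of the expanding and contracting subgroups, and they have global product structure.

Write a pseudo-orbit as $x_{i+1}=F(x_i)e_i$, with the $e_i$ in a fixed compact set. The class of $x_0^{-1}F^{-m}x_m$ in $G/G^-\cong G^+$ is obtained from the base point by composing the maps $w\mapsto A^{-1}(e_iw)$. In coordinates adapted to the lower central series, these maps are triangular. On each layer they are a fixed linear contraction plus a continuous function of $e_i$ and of the preceding layers. By induction on the layers, the classes stay in a bounded set. Thus $\Delta_D$ is bounded, and Theorem 1 is proved. $\square$

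### 4.2. Proofs of the corollaries

*Proof of Corollary 1.* A $D$-pseudo-orbit satisfies $d(x_0,F^{-m}x_m)\le DL^{m+1}$, where $L\ge2$ is a Lipschitz constant for $F^{-1}$. A polynomial in this quantity is at most exponential in $m$, so (iii) holds. $\square$

*Proof of Corollary 2.* Transport a compact unstable path by holonomy along a stable path of diameter at most $1$. As long as the transport is defined, the image has bounded diameter. Near a limiting time it therefore lies in a product neighborhood of a compact unstable disc, and the transport continues. So any stable path and any unstable path with a common origin span a rectangle. This property implies global product structure (see **[Br]** and **[H]**).

By (1), applying the hypothesis a bounded number of times gives
$$d^+(y,[y,z])\le C_D\big(1+d^+(x,[x,z])\big)\qquad\text{whenever }d(x,y)\le D.$$
For a $D$-pseudo-orbit, put $r_i=d^+(x_i,[x_i,F^{i-m}x_m])$. Then $r_m=0$ and $r_i\le C'_D(1+r_{i+1})$. This proves (iii). $\square$

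*Proof of Corollary 3.* Let $\delta$ be the developing map, from the universal cover to $\mathbb R^q$, where $q$ is the unstable dimension. It is constant on weak stable leaves and is a local homeomorphism on strong unstable leaves. Choose a smooth family of Euclidean norms $|\cdot|_x$ on $\mathbb R^q$, equivariant for the linear holonomy.

By compactness, there is $r>0$ such that $\delta$ maps a neighborhood $B(x)$ of $x$ in its strong unstable leaf homeomorphically onto the $|\cdot|_x$-ball of radius $r$ about $\delta(x)$. These neighborhoods have bounded diameter. The preimages of the balls of radius $r/2$ contain leaf balls of a fixed size.

For $t_0$ large, $\phi_{-t_0}B(\phi_{t_0}x)$ therefore lies in the half-size neighborhood of $x$. It follows that
$$|w|_{\phi_{t_0}x}\ge2|w|_x.\tag{5}$$
The increasing sets $\phi_{kt_0}B(\phi_{-kt_0}x)$ exhaust the leaf, and by (5) their images exhaust $\mathbb R^q$. So $\delta$ maps each strong unstable leaf homeomorphically onto $\mathbb R^q$.

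Let $\nu(x)$ be the logarithm of the volume density of $|\cdot|_x$. Deck transformations change $\nu$ by constants. The differential of $\int_0^{t_0}\nu\circ\phi_t\,dt$ thus descends to a closed $1$-form, which is positive on the flow by (5). A nearby closed form with rational periods gives a connected global section $\Sigma$. Its return map $f$ is Anosov.

Restrict $\delta$ and the norms to $\widetilde\Sigma$. The map $\delta$ is a homeomorphism on each unstable leaf of $f$, and a lift $F$ acts affinely on $\mathbb R^q$. For $w\in\mathbb R^q$, the map $x\mapsto W^+_x\cap\delta^{-1}(w)$ is a continuous retraction of $\widetilde\Sigma$ onto $\delta^{-1}(w)$. This fiber is therefore connected, so it is a single stable leaf. Hence $f$ has global product structure.

For a $D$-pseudo-orbit, put $r_i=|\delta(F^{i-m}x_m)-\delta(x_i)|_{x_i}$. Cocompactness gives $r_i\le C_D(1+r_{i+1})$, so $r_0$ is at most exponential in $m$. By (5), a number $O(m)$ of backward iterates brings $x_0$ and $[x_0,F^{-m}x_m]$ within bounded unstable distance. Their original unstable distance is thus at most exponential in $m$. Theorem 1 shows that $f$ is algebraic. $\square$

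Two questions remain.

**Question 1.** *Does global product structure alone imply condition (iii)?*

**Question 2.** *Must an Anosov flow with global product structure and at most exponential shadowing error have a global section?*
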